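\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\veps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}

\title{\textbf{The Optimal Number of Centers for Approximating\\
Euclidean $k$-Median and $k$-Means}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Euclidean $k$-median problem, we place $k$ centers anywhere in $\R^d$ so as to minimize the total distance from $n$ given points to their nearest centers. The $k$-means problem uses squared distances. A bi-criteria algorithm may place $\beta k$ centers and is compared with the best $k$ centers. Assuming the Unique Games Conjecture, Bhattacharya, Goyal and Jaiswal ruled out an approximation scheme for $\beta<1.015$ ($k$-median) and $\beta<1.28$ ($k$-means). They asked whether hardness persists for $\beta\ge2$, and whether some constant $\beta$ allows an approximation scheme.

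We answer both questions and determine the trade-off between cost and centers, including its leading constant. Assume $\mathsf{P}\ne\mathsf{NP}$. As $\veps\to0$, the number of centers that is necessary and sufficient for a polynomial-time $(1+\veps)$-approximation is
\[
\Big(\ln\frac{\sqrt2-1}{\veps}+o(1)\Big)k\ \text{ for $k$-median},
\qquad
\Big(\ln\frac1\veps+o(1)\Big)k\ \text{ for $k$-means}.
\]
The lower bound holds for every $\beta\ge1$: it is $\mathsf{NP}$-hard to beat the ratios $1+(\sqrt2-1)e^{-\beta}$ and $1+e^{-\beta}$, respectively. The algorithm is deterministic. For all large $\beta$, it achieves a ratio that is $\mathsf{NP}$-hard to achieve when the centers must come from a given list. In this regime, continuous Euclidean clustering is therefore strictly easier than discrete Euclidean clustering.
\end{abstract}

\section{Introduction}

We treat the two objectives together, using an exponent $z\in\{1,2\}$.

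\begin{definition}[$k$-median and $k$-means]
The input is a finite set $\X\subset\R^d$ of rational points and an integer $k\ge1$. The cost of a center set $C\subset\R^d$ is $\Phi(C,\X)=\sum_{x\in\X}\min_{c\in C}\|x-c\|^z$. We write $\OPT$ for the least cost of $k$ centers. The problem is called $k$-median when $z=1$ and $k$-means when $z=2$.
\end{definition}

Both $k$ and $d$ are part of the input. This is the \emph{continuous} version, and it is the one we mean unless we say otherwise. In the \emph{discrete} version, the input also lists the points at which centers may be placed.

Neither problem has a polynomial-time approximation scheme unless $\mathsf P=\mathsf{NP}$~\cite{ACKS,CKL}. A standard way to get close to the optimal cost in spite of this is to use more centers.

\begin{definition}[$(\alpha,\beta)$-approximation algorithm]
An $(\alpha,\beta)$-approximation algorithm runs in polynomial time and returns at most $\beta k$ centers of cost at most $\alpha\cdot\OPT$.
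\end{definition}

It is known that $\beta=O(\log(1/\veps))$ suffices for $\alpha=1+\veps$~\cite{MMSW,HT}. Bhattacharya, Goyal and Jaiswal~\cite{BGJ} proved the first lower bounds. Under the Unique Games Conjecture, $\alpha$ is bounded away from $1$ if $\beta<1.015$ for $k$-median, and if $\beta<1.28$ for $k$-means. Their paper ends by asking whether the problems stay hard with $2k$ or more centers, and whether one constant $\beta$ could work for all $\veps$. Both are instances of the following question.

\begin{quote}
\emph{How many centers does a polynomial-time algorithm need in order to come within a factor $1+\veps$ of the best $k$ centers?}
\end{quote}

We answer it up to an additive $o(k)$. Put
\[
\gamma_z=2^{z/2}-1,\qquad\text{so that }\gamma_1=\sqrt2-1\text{ and }\gamma_2=1.
\]

\begin{theorem}[Main Theorem]\label{thm:main}
Assume $\mathsf P\ne\mathsf{NP}$. Let $\beta_z(\veps)$ be the infimum of all $\beta\ge1$ for which a $(1+\veps,\beta)$-approximation algorithm exists. As $\veps\to0$,
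\[
\ln\frac{\gamma_z}{\veps}\ \le\ \beta_z(\veps)\ \le\ \ln\frac{\gamma_z}{\veps}+O\big((\log(1/\veps))^{-1/5}\big).
\]
\end{theorem}

Theorem~\ref{thm:main} follows by solving for $\beta$ in the next two theorems.

\begin{theorem}[Algorithm]\label{thm:alg}
Let $0<\delta\le1/10$ and $\beta\ge2^{21}\delta^{-5}$ be rational constants. There is a deterministic $\big(1+(\gamma_z+14\delta)e^{-\beta},\,\beta\big)$-approximation algorithm.
\end{theorem}

\begin{theorem}[Hardness]\label{thm:hard}
Let $\beta\ge1$ and $\veps>0$ be constants. Unless $\mathsf P=\mathsf{NP}$, there is no $\big(1+\gamma_ze^{-\beta}-\veps,\,\beta\big)$-approximation algorithm. For the discrete version, the same holds with $3^{z/2}-1$ in place of $\gamma_z$.
\end{theorem}

For example, with $2k$ centers it is $\mathsf{NP}$-hard to achieve ratio $1.056$ for $k$-median or $1.135$ for $k$-means.

The continuous version reduces to the discrete one with arbitrarily small loss (Lemma~\ref{lem:cand}). Since $\gamma_z<3^{z/2}-1$, the two theorems show that the converse fails.

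\begin{corollary}
Assume $\mathsf P\ne\mathsf{NP}$. For both objectives and all sufficiently large $\beta$, the optimal approximation ratio with $\beta k$ centers is strictly smaller for the continuous version than for the discrete version.
\end{corollary}

\noindent\underline{\it What is not proved}: Our bounds meet in the limit $\beta\to\infty$. They do not determine the optimal ratio for a fixed $\beta$, and in particular not for $\beta=1$. We have not optimized the constants in Theorem~\ref{thm:alg}, which says nothing for small $\beta$.

\subsection{Related Work}

Awasthi \emph{et al.}~\cite{ACKS} proved that Euclidean $k$-means is $\mathsf{APX}$-hard. The corresponding result for $k$-median is due to~\cite{BGJ}, under the Unique Games Conjecture, and to Cohen-Addad, Karthik and Lee~\cite{CKL}. For $\beta=1$, the latter paper proves $\mathsf{NP}$-hardness factors of $1.015$ for $k$-median and $1.06$ for $k$-means. It also introduces the Johnson Coverage Hypothesis, under which these factors become $1.08$ and $1.36$, and the discrete factors become about $1.27$ and $1.73$. At $\beta=1$, Theorem~\ref{thm:hard} gives the continuous factors $1.152$ and $1.367$. The statement of the hypothesis is a consequence of Lemma~\ref{lem:lines} below, with $t=1$.

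With exactly $k$ centers, the best published ratios we know are $1.71955$ for Euclidean $k$-median and $11/3+\veps$ for Euclidean $k$-means~\cite{Byrka}; see also~\cite{Anand}. For discrete $k$-median in general metrics, a recent manuscript~\cite{OAI} gives the optimal ratio $1+2/e+\veps$.

Bi-criteria algorithms go back to Lin and Vitter~\cite{LV}. For Euclidean $k$-means, Makarychev \emph{et al.}~\cite{MMSW} obtained ratios that approach $1$ exponentially fast in $\beta$. Hsu and Telgarsky~\cite{HT} analyzed greedy algorithms for both objectives. Adding centers greedily to a constant-factor solution gives ratio $1+O(e^{-\beta})$. Theorem~\ref{thm:alg} identifies the best possible constant in this expression.

\subsection{Comparison with~\cite{BGJ} and Technical Contribution}

The constant $\gamma_z$ has a simple meaning. Think of a point that lies at distance $1$ from its optimal center. With $\beta k$ centers, we fail to serve it at that distance with probability about $e^{-\beta}$. We can then hope to serve it from another \emph{data point} of its cluster, at distance about $\sqrt2$. We show that this hope can be realized, and that nothing better is possible.

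\paragraph{The algorithm.}
Sampling $\beta k$ centers from an LP solution gives the failure probability $e^{-\beta}$. The difficulty is to supply the fallback centers. Spending $\delta k$ centers on them multiplies the failure probability by $e^{\delta}$, so we can afford only $o(k)$ of them. On some instances that is far too few.

We therefore prove a dichotomy. Either one data point improves the fallback distances of many clusters' worth of points, and we open it, or the fractional neighborhoods of nearby points overlap substantially. In the second case we group the LP solution into bundles and draw exactly one sample from each. This pushes the failure probability of the affected points \emph{below} $e^{-\beta}$, at no cost in centers. One potential function measures progress in both cases. The dichotomy rests on Lemma~\ref{lem:geo}, which handles points at all distance scales simultaneously.

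Filtering and sampling one center per bundle are standard~\cite{LV,CS,MMSW}. Positive semidefiniteness has been used in other ways for Euclidean clustering in~\cite{Anand,Byrka}.

\paragraph{The lower bound.}
The reduction in~\cite{BGJ} starts from Vertex Cover. That problem has a $2$-approximation, so the reduction cannot reach $\beta=2$. We start from Feige's coverage instances~\cite{Feige} and convert them into instances of covering a subset of a grid $\Sigma^m$ by axis-parallel lines. Each line is labeled with a set of the coverage instance, using the generalized inner product of Babai, Nisan and Szegedy~\cite{BNS}. The sparse counting lemma of Conlon, Fox and Zhao~\cite{CFZ} shows that soundness is preserved.

We embed the grid by indicator vectors, as in~\cite{ACKS,CKL}. A continuous center may serve several lines partially. We show that its total benefit is at most that of one line, and then apply the covering bound at every budget.

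\section{Useful Facts and Inequalities}

We write $a_+=\max\{a,0\}$. The first lemma is a standard discretization; for $z=2$ it is due to Inaba, Katoh and Imai~\cite{IKI}.

\begin{lemma}\label{lem:cand}
Let $L$ be the set of averages of $t$ points of $\X$, with repetition allowed. Some set of at most $k$ points of $L$ has cost at most $(1+1/t)\OPT$.
\end{lemma}

\begin{proof}
Consider an optimal cluster $A$ with center $c$. Since $\X\subseteq L$, we may assume that $d_x=\|x-c\|>0$ for all $x\in A$. Put $\pi_x=d_x^{z-2}$. Optimality of $c$ gives $\sum_x\pi_x(x-c)=0$. Let $c'$ be the average of $t$ independent points of $A$, drawn proportionally to $\pi$. Then
\[
\E\sum_x\pi_x\|x-c'\|^2=\sum_xd_x^z+\Big(\sum_x\pi_x\Big)\E\|c-c'\|^2=(1+1/t)\sum_xd_x^z .
\]
This proves the case $z=2$. For $z=1$, also use $\|x-c'\|\le\frac12(\pi_x\|x-c'\|^2+d_x)$.
\end{proof}

\begin{fact}\label{fact:miss}
If $p_1,p_2,\ldots\in[0,1]$, then $\prod_i(1-p_i)\le\exp\big(-\sum_ip_i-\frac12\sum_ip_i^2\big)$.
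\end{fact}

The next lemma says that if the points of a cluster have fallback distances above $\sqrt2$ times their radii, then opening one of these points helps the others.

\begin{lemma}\label{lem:geo}
Let $S\subset\R^d$ be finite and let $c\in\R^d$. For $x\in S$, let $\rho_x\ge\|x-c\|$, let $w_x,e_x\ge0$, and put $B_x=2\rho_x^2+e_x$. Then
\[
\sum_{y\in S}w_ye_y\sum_{x\in S}w_x\big(B_x-\|x-y\|^2\big)_+\ \ge\ \frac12\Big(\sum_{x\in S}w_xe_x\Big)^2 .
\]
\end{lemma}

\begin{proof}
Put $v_x=x-c$ and $K_{xy}=w_xw_y\min\{e_x,e_y\}$. Then
\[
\sum_{x,y}K_{xy}\langle v_x,v_y\rangle=\int_0^\infty\Big\|\sum_{x:\,e_x>t}w_xv_x\Big\|^2dt\ \ge\ 0 .
\]
Since $K$ is symmetric, the left side of the lemma is at least
\begin{align*}
\sum_{x,y}K_{xy}\big(B_x-\|v_x-v_y\|^2\big)
&\ge\sum_{x,y}K_{xy}\big(B_x-2\|v_x\|^2\big)\\
&\ge\sum_{x,y}K_{xy}e_x=\frac12\sum_{x,y}K_{xy}(e_x+e_y).
\end{align*}
Finally, $\min\{e_x,e_y\}(e_x+e_y)\ge e_xe_y$.
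\end{proof}

The last lemma limits what one center can do in the hardness proof.

\begin{lemma}\label{lem:sep}
Let $A$ be a finite set of points with pairwise squared distances at least $2$. For every point $c$, we have $\sum_{a\in A}(1-\|a-c\|^2)_+\le1$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_t$ be the points that give positive terms, and assume $t\ge1$. Then $\sum_i\|a_i-c\|^2\ge\frac1t\sum_{i<j}\|a_i-a_j\|^2\ge t-1$.
\end{proof}

\section{Bi-criteria Approximation Algorithm}\label{sec:alg}

This section proves Theorem~\ref{thm:alg}, apart from one lemma that is proved in Section~\ref{sec:bundles}. Put $\eta=\delta e^{-\beta}$.

\subsection{The Fractional Solution}

Take the set $L$ of Lemma~\ref{lem:cand} for a sufficiently large constant $t$. For $x\in\X$ and $c\in L$, let $D(x,c)\ge\|x-c\|^z$ be a rational upper bound with sufficiently small relative error. Then some set of at most $k$ points of $L$ has $D$-cost at most $(1+\eta)\OPT$. If $k<1/\delta$, we find such a set by enumeration. Otherwise, we solve the linear program
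\[
\min\sum_{x,c}D(x,c)u_{xc}
\quad\text{subject to}\quad
\sum_cu_{xc}=1,\quad 0\le u_{xc}\le y_c,\quad \sum_cy_c=k .
\]
Its value $\Lambda$ is at most $(1+\eta)\OPT$. If $\Lambda=0$, then $\X$ has at most $k$ distinct points and we return them. So assume $\Lambda>0$.

Lay out the solution on the interval $\Omega=[0,k)$ by giving each $c\in L$ a subinterval of length $y_c$. Write $c(\omega)$ for the center whose subinterval contains $\omega$, and $|A|$ for the length of a set $A\subseteq\Omega$. For $x\in\X$, let $F_x$ consist of the initial part of length $u_{xc}$ of the subinterval of each $c$. Thus $|F_x|=1$. Define $r_x\ge0$ and $\rho_x$ by
\[
r_x^z=\int_{F_x}D(x,c(\omega))\,d\omega,\qquad \rho_x=(1+\delta)r_x .
\]
Then $\sum_xr_x^z=\Lambda$. By Markov's inequality, we can fix sets $H_x,N_x\subseteq F_x$ such that
\begin{align}
|H_x|&=1/2, & \|x-c(\omega)\|&\le2r_x\quad\text{for all }\omega\in H_x,\label{eq:H}\\
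|N_x|&=\delta/2, & D(x,c(\omega))&\le\rho_x^z\quad\text{for all }\omega\in N_x.\label{eq:N}
\end{align}
We take these sets to be unions of polynomially many half-open intervals with rational endpoints. Let $\X_+=\{x\in\X:r_x>0\}$. A \emph{bundle} is a subset of $\Omega$ of positive length.

\begin{lemma}\label{lem:key}
In polynomial time we can compute a set $Z\subseteq\X$ of at most $\delta k$ points, a list $\G$ of bundles, and numbers $B_x\ge0$ and $f_x\in(0,1]$ for $x\in\X_+$, with the following properties.
\begin{enumerate}
\item[(a)] For every $\omega\in\Omega$, we have $\sum_{G\in\G:\,\omega\in G}1/|G|\le\beta-1$.
\item[(b)] Suppose we open $Z$, and open $c(\omega)$ for an arbitrary $\omega$ in each bundle. Then every $x\in\X_+$ has an open center within distance $\sqrt{B_x}$, and every other point of $\X$ has one at distance $0$.
\item[(c)] For every $x\in\X_+$, we have $\exp\big(-\frac12\sum_{G\in\G}(|N_x\cap G|/|G|)^2\big)\le f_x$.
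\item[(d)] $\sum_{x\in\X_+}f_x\,r_x^{z-2}\,(B_x-2\rho_x^2)_+\le\delta\Lambda$.
\end{enumerate}
\end{lemma}

Here $\sqrt{B_x}$ is the fallback distance of $x$, and $f_x$ is the factor by which the bundles reduce its failure probability. Property (d) says that, on average, either the fallback distance is at most about $\sqrt2\rho_x$ or the factor is small.

\subsection{Rounding and Its Cost}

Let $n_0=\lfloor\beta k\rfloor-\lfloor\delta k\rfloor$ and $s=n_0/k$. Since $k\ge1/\delta$, we have $s\ge\beta-2\delta$. We draw $n_0$ independent samples from $\Omega$.

First, draw one uniform sample from each bundle. By (a), the function
\[
\omega\mapsto s-\sum_{G\in\G:\,\omega\in G}1/|G|
\]
is nonnegative. Its integral is $n_0$ minus the number of bundles. Draw this many further samples, with density proportional to the function. The densities of all the samples now add up to the constant $s$.

Open $Z$, and open $c(\omega)$ for every sample $\omega$. This uses at most $\beta k$ centers. By Fact~\ref{fact:miss} and (c), for every set $A\subseteq\Omega$,
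\begin{equation}\label{eq:miss}
\Pr[\text{no sample lies in }A]\le
\begin{cases}
e^{-s|A|}&\text{always},\\
f_x\,e^{-s|A|}&\text{if }A\supseteq N_x .
\end{cases}
\end{equation}

Fix $x\in\X_+$. Let $A_t=\{\omega\in F_x:D(x,c(\omega))\le t\}$, so that $\int_0^\infty(1-|A_t|)\,dt=r_x^z$. The cost of $x$ exceeds $t$ only if no sample lies in $A_t$. By (b), it never exceeds $B_x^{z/2}$. Convexity gives
\[
e^{-s|A_t|}\le(1-e^{-s})(1-|A_t|)+e^{-s}.
\]
Put $t_x=(2\rho_x^2)^{z/2}$. By~\eqref{eq:N}, we have $A_t\supseteq N_x$ for $t\ge t_x$. Integrating~\eqref{eq:miss} over $0\le t\le B_x^{z/2}$ yields
\[
\E[\text{cost of }x]\le(1-e^{-s})r_x^z+e^{-s}\Big(t_x+f_x\big(B_x^{z/2}-t_x\big)_+\Big).
\]
We have $t_x\le(2^{z/2}+5\delta)r_x^z$. We also have $(B_x^{z/2}-t_x)_+\le r_x^{z-2}(B_x-2\rho_x^2)_+$. For $z=2$ this is an equality, and for $z=1$ it holds because $\sqrt{B_x}+\sqrt2\rho_x\ge r_x$.

Points outside $\X_+$ cost nothing. Summing over $x$ and using (d) and $e^{2\delta}\le1+3\delta$, we bound the expected total cost by
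\[
\big(1+(\gamma_z+6\delta)e^{-s}\big)\Lambda\ \le\ \big(1+(\gamma_z+11\delta)e^{-\beta}\big)\Lambda .
\]

The samples are independent, and each induces an explicit distribution on $L$. Hence the conditional expected cost can be computed in polynomial time to additive accuracy $\eta\Lambda/(2n_0)$. Fixing the samples one at a time by the method of conditional expectations loses at most $\eta\Lambda$. The final cost is at most
\[
\big(1+(\gamma_z+11\delta)e^{-\beta}+\eta\big)(1+\eta)\OPT\ \le\ \big(1+(\gamma_z+14\delta)e^{-\beta}\big)\OPT .
\]
This proves Theorem~\ref{thm:alg}. It remains to prove Lemma~\ref{lem:key}.

\section{Constructing the Bundles}\label{sec:bundles}

\subsection{The Initial Bundles}

Scan $\X$ in nondecreasing order of $r_x$. Add $H_x$ to $\G$ if it is disjoint from all sets added so far. These bundles contribute at most $2$ to the sum in (a).

For every $x$, there is a selected set $H_y$ that meets $H_x$ and has $r_y\le r_x$. By~\eqref{eq:H}, every center from $H_y$ is within distance $2r_x+4r_y\le6r_x$ of $x$. So (b) and (c) hold with
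\[
Z=\emptyset,\qquad B_x=36r_x^2,\qquad f_x=1 .
\]

From now on, $x$ ranges over $\X_+$. For the current values of $B_x$ and $f_x$, and for $y\in\X$, define
\[
w_x=f_xr_x^{z-2},\qquad e_x=(B_x-2\rho_x^2)_+,\qquad g_{xy}=(B_x-\|x-y\|^2)_+ .
\]
All these numbers are rational. Our potential is $\Psi=\sum_xw_xB_x$. It is nonnegative and initially equals $36\Lambda$. Put $\tau=36\Lambda/(\delta k)$.

\subsection{The Procedure}

We repeat the following round until it stops.

\begin{enumerate}
\item While some $y\in\X$ has $\sum_xw_xg_{xy}\ge\tau$, add $y$ to $Z$ and replace every $B_x$ by $\min\{B_x,\|x-y\|^2\}$.
\item If $\sum_xw_xe_x\le\delta\Lambda$, stop.
\item Set $R=\Omega$. Call $x$ \emph{active} if $e_x>0$ and $|N_x\cap R|\ge\delta/4$. While there is an active point, choose an active $y$ for which $G=N_y\cap R$ satisfies
\begin{equation}\label{eq:choice}
\sum_{x\text{ active}}w_xg_{xy}|N_x\cap G|\ \ge\ \frac12\sum_{x\text{ active}}w_xe_x|N_x\cap G| .
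\end{equation}
Add $G$ to $\G$ and remove it from $R$.
\item For the bundles $G$ made in this round, put $a_{xG}=|N_x\cap G|/|G|$ and $\sigma_x=\sum_Ga_{xG}^2$. Multiply every $f_x$ by $1-\sigma_x/4$.
\end{enumerate}

\begin{lemma}
In Step 3, a point $y$ satisfying~\eqref{eq:choice} exists.
\end{lemma}

\begin{proof}
For $\omega\in R$, let $S_\omega$ be the set of active $x$ with $\omega\in N_x$. By~\eqref{eq:N}, we may apply Lemma~\ref{lem:geo} to $S_\omega$ with $c=c(\omega)$. Integrating over $\omega\in R$ gives
\[
\sum_{y}w_ye_y\sum_{x}w_xg_{xy}|N_x\cap N_y\cap R|\ \ge\ \frac12\sum_{y}w_ye_y\sum_{x}w_xe_x|N_x\cap N_y\cap R| ,
\]
where all sums are over active points. The weights $w_ye_y$ are positive, so some $y$ satisfies~\eqref{eq:choice}.
\end{proof}

The bundles of one round are disjoint, and their lengths lie in $[\delta/4,\delta/2]$. So a round makes at most $4k/\delta$ bundles, and it adds at most $4/\delta$ to the sum in (a).

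Moreover, $\sigma_x\le\sum_Ga_{xG}\le2$. For $\sigma\in[0,2]$ we have $e^{-\sigma/2}\le1-\sigma/4$, so Step 4 preserves (c). Property (b) is also preserved, and (d) is the stopping condition.

The potential never increases. Each point added to $Z$ lowers it by at least $\tau$, so $|Z|\le\delta k$.

\subsection{The Number of Rounds}

\begin{lemma}
In each round that does not stop, Step 4 lowers $\Psi$ by at least $\delta^4\Lambda/9216$.
\end{lemma}

\begin{proof}
All values of $w_x$, $e_x$ and $g_{xy}$ below are those during Step 3. For a bundle $G$ of this round, let $m_G=\sum_xw_xe_xa_{xG}$, summed over the points that were active when $G$ was chosen.

Every $x$ with $e_x>0$ starts out active, and more than $\delta/4$ of $N_x$ is removed while it is active. Since $|G|\le\delta/2$, we get
\[
\sum_Gm_G\ \ge\ \frac12\sum_xw_xe_x\ \ge\ \frac{\delta\Lambda}{2}.
\]
There are at most $4k/\delta$ bundles, so $\sum_Gm_G^2\ge\delta^3\Lambda^2/(16k)$.

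Let $y$ be the point that defined $G$. By~\eqref{eq:choice}, $\sum_xw_xg_{xy}a_{xG}\ge m_G/2$. Since Step 1 has ended, $\sum_xw_xg_{xy}<\tau$. The Cauchy--Schwarz inequality now gives
\[
\sum_xw_xB_xa_{xG}^2\ \ge\ \sum_xw_xg_{xy}a_{xG}^2\ \ge\ \frac{m_G^2}{4\tau}.
\]
Thus Step 4 lowers $\Psi$ by
\[
\frac14\sum_G\sum_xw_xB_xa_{xG}^2\ \ge\ \frac1{16\tau}\cdot\frac{\delta^3\Lambda^2}{16k}\ =\ \frac{\delta^4\Lambda}{9216}.\qedhere
\]
\end{proof}

At most $36\cdot9216\,\delta^{-4}$ rounds create bundles. The sum in (a) is therefore at most
\[
2+144\cdot9216\,\delta^{-5}\ \le\ 2^{21}\delta^{-5}-1\ \le\ \beta-1 .
\]
The number of rounds is constant, and every bundle is a Boolean combination of the sets $H_x$ and $N_x$. So the procedure runs in polynomial time. This proves Lemma~\ref{lem:key}.

\section{Bi-criteria Hardness of Approximation}\label{sec:hard}

Let $\Sigma$ be a finite set. For $x\in\Sigma^m$, write $x_{-\ell}$ for $x$ with coordinate $\ell$ omitted. A \emph{line} in direction $\ell$ consists of all points of $\Sigma^m$ with a given value of $x_{-\ell}$. We reduce from the following problem, whose hardness is proved in Section~\ref{sec:lines}.

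\begin{lemma}\label{lem:lines}
For every $\veps>0$ there is an integer $m\ge3$ such that the following holds for every constant $K$. Given $\Sigma$, a set $Y\subseteq\Sigma^m$, and an integer $k$ with $|Y|\ge Kk$, it is $\mathsf{NP}$-hard to distinguish between these cases.
\begin{itemize}
\item Yes: $k$ lines cover $Y$.
\item No: for every real $t\ge0$, any $tk$ or fewer lines miss at least $(e^{-t}-\veps)|Y|$ points of $Y$.
\end{itemize}
\end{lemma}

Fix $\beta\ge1$ and $0<\veps\le1/2$. Apply the lemma with $K=\beta(4m/\veps^2)^m/\veps$.

Work in $\R^{[m]\times\Sigma}$, with standard basis $\mathbf e_{\ell,\sigma}$. For $x\in Y$, and for the line $\lambda$ through a point $x\in\Sigma^m$ in direction $\ell$, define
\[
p_x=\sum_{i=1}^m\mathbf e_{i,x_i},\qquad a_\lambda=\sum_{i\ne\ell}\mathbf e_{i,x_i}.
\]
The clustering instance consists of $\X=\{p_x:x\in Y\}$ and $k$.

The squared distance $\|p_x-a_\lambda\|^2$ equals $1$ if $x\in\lambda$, and is at least $3$ otherwise. The points $a_\lambda$ are distinct $0/1$ vectors of equal weight, so their pairwise squared distances are at least $2$.

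\subsection{Completeness}

In the Yes case, open $a_\lambda$ for each of the $k$ covering lines. This shows that $\OPT\le|Y|$.

\subsection{Soundness}

Consider a No instance and any set $C$ of at most $\beta k$ centers.

Call $x\in Y$ \emph{exceptional} if some $c\in C$ satisfies $\|p_x-c\|^2<2$ and $c_{\ell,x_\ell}>\veps$ for all $\ell$. Such a center has $\|c\|\le\sqrt m+\sqrt2\le2\sqrt m$, so at most $4m/\veps^2$ of its coordinates exceed $\veps$. Hence at most $\beta k(4m/\veps^2)^m\le\veps|Y|$ points are exceptional.

For each line $\lambda$ and each $x\in Y$, define
\[
h(\lambda)=\max_{c\in C}\big(1-\|a_\lambda-c\|^2\big)_+,\qquad H(x)=\max_{\lambda\ni x}h(\lambda).
\]
These values lie in $[0,1]$, and Lemma~\ref{lem:sep} gives $\sum_\lambda h(\lambda)\le\beta k$.

Suppose $x$ is not exceptional and $c\in C$ satisfies $\|p_x-c\|^2<2$. Then $c_{\ell,x_\ell}\le\veps$ for some $\ell$. For the line $\lambda$ through $x$ in that direction,
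\[
\|p_x-c\|^2=\|a_\lambda-c\|^2+1-2c_{\ell,x_\ell}\ \ge\ 2-H(x)-2\veps .
\]
The resulting bound is trivially true when $\|p_x-c\|^2\ge2$. Since $u\mapsto u^{z/2}$ is concave, every nonexceptional $x$ has cost at least
\begin{equation}\label{eq:pointcost}
(2-H(x))^{z/2}-2\veps\ \ge\ 1+\gamma_z(1-H(x))-2\veps .
\end{equation}

For $\theta\in[0,1]$, let $t(\theta)k$ be the number of lines with $h(\lambda)>\theta$. Then $\int_0^1t(\theta)\,d\theta\le\beta$. These lines miss exactly the points with $H(x)\le\theta$. The No guarantee and Jensen's inequality give
\[
\E_{x\in Y}[1-H(x)]=\int_0^1\Pr_{x\in Y}[H(x)\le\theta]\,d\theta\ \ge\ \int_0^1e^{-t(\theta)}\,d\theta-\veps\ \ge\ e^{-\beta}-\veps .
\]
The right side of~\eqref{eq:pointcost} is at most $2$, so discarding the exceptional points loses at most $2\veps|Y|$. We conclude that
\[
\Phi(C,\X)\ \ge\ (1+\gamma_ze^{-\beta}-5\veps)|Y| .
\]

For the discrete version, allow only the points $a_\lambda$ as centers. Completeness is unchanged. In the No case, every missed point costs at least $3^{z/2}$. So the total cost is at least $\big(1+(3^{z/2}-1)(e^{-\beta}-\veps)\big)|Y|$.

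As $\veps$ is arbitrary, Theorem~\ref{thm:hard} follows. It remains to prove Lemma~\ref{lem:lines}.

\section{Hardness of Covering by Lines}\label{sec:lines}

\subsection{Covering a Partite Hypergraph}

We first adapt Feige's construction~\cite{Feige} so that it applies at every budget.

\begin{lemma}\label{lem:hyper}
For every $\veps>0$ there are constants $m\ge3$ and $M$ with the following property. Given a hypergraph with edge set $E\subseteq V_1\times\dots\times V_m$ and an integer $\kappa$ with $\kappa\le|E|\le M\kappa$, it is $\mathsf{NP}$-hard to distinguish between these cases.
\begin{itemize}
\item Yes: some $\kappa$ vertices meet every edge.
\item No: every vertex set $R$ misses at least $(e^{-|R|/\kappa}-\veps)|E|$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following consequence of the PCP theorem and parallel repetition~\cite{Raz,Feige}. A label cover instance is a biregular bipartite graph $(U,W)$ with alphabets $\Sigma_U,\Sigma_W$ and a map $\pi_{uw}:\Sigma_U\to\Sigma_W$ on each edge. A labeling satisfies $uw$ if $\pi_{uw}$ sends the label of $u$ to that of $w$. For every $\sigma>0$, it is $\mathsf{NP}$-hard to distinguish satisfiable instances from those in which no labeling satisfies more than a $\sigma$ fraction of the edges. This holds with degrees and alphabet sizes bounded in terms of $\sigma$.

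\emph{Construction.} Fix an integer $q\ge2$. The \emph{elements} are the tuples $(w,u_1,\dots,u_q,\varphi)$, where each $u_i$ is a neighbor of $w$ and $\varphi:\Sigma_W\to[q]$. For every $(u,a)\in U\times\Sigma_U$ there is a \emph{set}. It contains such an element if, for some $i$, we have $u_i=u$ and $\varphi(\pi_{uw}(a))=i$. Put $\kappa=|U|$. The number of elements lies between $q\kappa$ and a constant times $\kappa$.

The sets have bounded size, and each element lies in a bounded number of sets. So we can greedily color the sets with a constant number $m-1\ge2$ of colors, giving intersecting sets different colors. For each element, and each color in $[m]$ that does not occur among the sets containing it, add a singleton set of that color.

Let $V_\ell$ consist of the sets of color $\ell$. Each element now lies in exactly one set of each color, and so defines an edge. Color $m$ makes these edges distinct.

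\emph{Yes case.} Take the $\kappa$ sets given by a satisfying labeling. They cover every element: choose $i$ to be the value of $\varphi$ at the label of $w$.

\emph{No case.} We may assume that $\veps<1$ and that $t=|R|/\kappa$ is at most $t_0=\ln(1/\veps)$. The added singletons in $R$ cover at most a $t_0/q$ fraction of the elements. The other sets in $R$ give a list $L_u\subseteq\Sigma_U$ for each $u$, of average size at most $t$.

Choose a random element, and put $I_i=\pi_{u_iw}(L_{u_i})$. Each $u_i$ is uniform in $U$. So, for any $J\ge1$, the probability that some $|L_{u_i}|$ exceeds $J$ is at most $qt_0/J$.

For $i\ne j$, the probability that $I_i\cap I_j\ne\emptyset$ and $|L_{u_i}|,|L_{u_j}|\le J$ is at most $J^2\sigma$. To see this, label each $u$ by a random member of its list. Label each $w$ by projecting a random member of the list of a random neighbor, using arbitrary labels for empty lists. The expected fraction of satisfied edges is at least the probability in question divided by $J^2$.

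Whenever the $I_i$ are pairwise disjoint, the probability over $\varphi$ that the lists miss the element is $(1-1/q)^{\sum_i|I_i|}\ge(1-1/q)^{\sum_i|L_{u_i}|}$. By Jensen's inequality, $R$ misses a fraction of at least
\[
(1-1/q)^{qt}-t_0/q-qt_0/J-q^2J^2\sigma .
\]
Choosing $q$ large, then $J$ large, and then $\sigma$ small makes this at least $e^{-t}-\veps$ for all $t\le t_0$.
\end{proof}

\subsection{Dense Models}

Consider functions $\nu_1,\dots,\nu_m\ge0$, where $\nu_\ell$ is defined on $\Sigma^{[m]\setminus\{\ell\}}$. Draw $x^0,x^1\in\Sigma^m$ independently and uniformly. For $b\in\{0,1\}^{[m]\setminus\{\ell\}}$, write $x^b=(x_i^{b_i})_{i\ne\ell}$. The functions satisfy the \emph{linear forms condition with error $\xi$} if
\[
\Big|\E\prod_{(\ell,b)\in I}\nu_\ell(x^b)-1\Big|\le\xi
\qquad\text{for every set $I$ of pairs $(\ell,b)$.}
\]

For a function $f$ of $m-1$ variables, the \emph{cut norm} $\|f\|_\square$ is the maximum of $|\E[f\prod_i\one_{A_i}]|$. The product has one factor per variable, and membership in $A_i$ does not depend on variable $i$. In particular, $|\E f|\le\|f\|_\square$.

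Applying the Cauchy--Schwarz inequality $m-1$ times gives
\[
\|\nu_\ell-1\|_\square^{2^{m-1}}\le\E\prod_b(\nu_\ell(x^b)-1).
\]
So $\|\nu_\ell-1\|_\square\to0$ as the error in the linear forms condition tends to zero.

We use the sparse weak regularity lemma and the counting lemma of Conlon, Fox and Zhao, in the following form.

\begin{fact}[{\cite[Section 2]{CFZ}}]\label{fact:cfz}
For every $m\ge3$ and $\veps>0$, there is $\xi>0$ such that the following hold for all sufficiently large $\Sigma$.
\begin{enumerate}
\item[(i)] If $0\le f\le\nu$ and $\|\nu-1\|_\square\le\xi$, then some $[0,1]$-valued $\tilde f$ satisfies $\|f-\tilde f\|_\square\le\veps$.
\item[(ii)] Suppose $\nu_1,\dots,\nu_m$ satisfy the linear forms condition with error $\xi$. Suppose also that $0\le f_\ell\le\nu_\ell$, $0\le\tilde f_\ell\le1$ and $\|f_\ell-\tilde f_\ell\|_\square\le\xi$ for all $\ell$. Then
\[
\Big|\E_{x\in\Sigma^m}\prod_\ell f_\ell(x_{-\ell})-\E_{x\in\Sigma^m}\prod_\ell\tilde f_\ell(x_{-\ell})\Big|\le\veps .
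\]
\end{enumerate}
\end{fact}

\subsection{From Vertices to Lines}

We now prove Lemma~\ref{lem:lines}, with $4\veps$ in place of $\veps$. Take an instance from Lemma~\ref{lem:hyper}.

\paragraph{Construction.}
Add isolated vertices so that all parts have the same size $Q$, a power of two. Identify each part with the field $\F_Q$. We may take $Q$ to exceed any given constant. Below, $o(1)$ refers to $Q\to\infty$ with $m$, $M$ and $\veps$ fixed.

Put $h=2^m$, $\Sigma=\F_Q^{[m]\times[h]}$ and $N=|\Sigma|=Q^{mh}$. Write the $i$th coordinate of $x\in\Sigma^m$ as $x_i=(x_{i,\ell,j})_{\ell\in[m],\,j\in[h]}$. Label the line through $x$ in direction $\ell$ by the vertex
\[
g_\ell(x_{-\ell})=\sum_{j=1}^h\ \prod_{i\ne\ell}x_{i,\ell,j}\ \in V_\ell .
\]
Define
\[
Y=\{x\in\Sigma^m:(g_1(x_{-1}),\dots,g_m(x_{-m}))\in E\}.
\]
Let $k$ be $\kappa$ times the largest number of lines that share a label. The construction takes polynomial time. For $v\in V_\ell$, put $\nu_v=Q\cdot\one[g_\ell=v]$.

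\begin{lemma}\label{lem:lf}
For every $(v_1,\dots,v_m)\in V_1\times\dots\times V_m$, the functions $\nu_{v_1},\dots,\nu_{v_m}$ satisfy the linear forms condition with error $o(1)$, uniformly in the tuple.
\end{lemma}

\begin{proof}
Different $g_\ell$ use disjoint sets of field variables, so the expectation factors over $\ell$. Fix $\ell$, a vertex $v\in V_\ell$, and a set $I\subseteq\{0,1\}^{[m]\setminus\{\ell\}}$. For a nontrivial additive character $\chi$ of $\F_Q$,
\[
\E\prod_{b\in I}\nu_v(x^b)=\sum_{a\in\F_Q^I}\E\,\chi\Big(\sum_{b\in I}a_b\big(g_\ell(x^b)-v\big)\Big).
\]
The term $a=0$ equals $1$. Any other term has absolute value $|\E\chi(P_a)|^h$, where
\[
P_a=\sum_{b\in I}a_b\prod_{i\ne\ell}y_{i,b_i}
\]
and the $y_{i,0},y_{i,1}\in\F_Q$ are independent and uniform.

The polynomial $P_a$ is linear in the last pair of variables. At least one of its two coefficients there is a nonzero polynomial of degree $m-2$ in the other variables. Averaging over the last pair gives zero unless that coefficient vanishes. By the Schwartz--Zippel lemma, $|\E\chi(P_a)|\le m/Q$. Since $|I|\le h/2$, the total error is at most $Q^{h/2}(m/Q)^h=o(1)$.
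\end{proof}

In particular, each label occurs on $(1+o(1))N^{m-1}/Q$ lines, and each edge accounts for $(1+o(1))N^m/Q^m$ points of $Y$. Hence
\begin{equation}\label{eq:sizes}
k=(1+o(1))\frac{\kappa N^{m-1}}{Q},\qquad |Y|=(1+o(1))\frac{|E|N^m}{Q^m}.
\end{equation}
So $|Y|/k\ge(1-o(1))N/Q^{m-1}$, which exceeds $K$ for large $Q$.

\paragraph{Yes case.}
Take all lines whose labels lie in a cover of $E$ of size $\kappa$. There are at most $k$ of them, and they cover $Y$.

\paragraph{No case.}
Choose at most $tk$ lines, where we may assume $t\le\ln(1/\veps)$. For $v\in V_\ell$, define
\[
f_v(x_{-\ell})=\nu_v(x_{-\ell})\cdot\one[\text{the line through $x$ in direction $\ell$ is not chosen}].
\]
The number of missed points of $Y$ is exactly
\begin{equation}\label{eq:missed}
\frac{N^m}{Q^m}\sum_{(v_1,\dots,v_m)\in E}\E_x\prod_\ell f_{v_\ell}(x_{-\ell}).
\end{equation}
Moreover,~\eqref{eq:sizes} gives
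\[
\sum_v\E(\nu_v-f_v)\le Qtk/N^{m-1}=(1+o(1))t\kappa .
\]

Let $\xi\le\veps/(2mM)$ be a constant small enough for Fact~\ref{fact:cfz}(ii). For large $Q$, Lemma~\ref{lem:lf} and Fact~\ref{fact:cfz}(i) give $[0,1]$-valued functions $\tilde f_v$ with $\|f_v-\tilde f_v\|_\square\le\xi$. We fix one such function for each vertex $v$, and use it in all edges through $v$.

Form a random vertex set $R$ as follows. Choose $x\in\Sigma^m$ uniformly. Then include each nonisolated vertex $v\in V_\ell$ independently with probability $1-\tilde f_v(x_{-\ell})$. There are at most $mM\kappa$ nonisolated vertices, so for large $Q$,
\[
\E|R|\le(1+o(1))t\kappa+mM\kappa(\xi+o(1))\le(t+\veps)\kappa .
\]

The set $R$ misses the edge $(v_1,\dots,v_m)$ with probability $\E_x\prod_\ell\tilde f_{v_\ell}(x_{-\ell})$. The No guarantee of Lemma~\ref{lem:hyper} and Jensen's inequality give
\[
\frac1{|E|}\sum_{(v_1,\dots,v_m)\in E}\E_x\prod_\ell\tilde f_{v_\ell}(x_{-\ell})\ \ge\ \E\,e^{-|R|/\kappa}-\veps\ \ge\ e^{-t}-2\veps .
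\]
By Fact~\ref{fact:cfz}(ii), replacing $\tilde f$ by $f$ changes each summand by at most $\veps$. By~\eqref{eq:sizes} and~\eqref{eq:missed}, the chosen lines therefore miss at least $(e^{-t}-4\veps)|Y|$ points once $Q$ is large. This proves Lemma~\ref{lem:lines}.

\section{Conclusion}

Assuming $\mathsf P\ne\mathsf{NP}$, the best polynomial-time ratio with $\beta k$ centers is
\[
1+\big(2^{z/2}-1+O(\beta^{-1/5})\big)e^{-\beta}.
\]
No constant $\beta$ allows an approximation scheme for Euclidean $k$-median or $k$-means, and for large $\beta$ the freedom to place centers anywhere strictly helps.

The main remaining question is the optimal ratio with exactly $k$ centers. It would also be useful to know how small the error term $O(\beta^{-1/5})$ can be made, and whether the continuous version is strictly easier than the discrete one already at $\beta=1$.

\end{document}
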